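\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref,times}
\newtheorem{prop}{Proposition}[subsection]
\newcommand{\s}{\mathsf}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Lim}{\mathbf\Lambda}
\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\CAT}{\mathrm{CAT}(-1)}
\newcommand{\stmt}[2]{\par\medskip\noindent{\bf #1}\ {\sl #2}\par\medskip}
\newcommand{\deff}[1]{\par\medskip\noindent{\bf Definition.} #1\par\medskip}

\title{Kleinian groups without Floyd maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every sufficiently large $n$, a cocompact arithmetic lattice in
$\mathrm{Isom}\,\mathbb H^n$ contains a closed surface group whose limit set is connected but not locally connected.
This limit set is not a continuous image of the circle, so there is neither a Floyd map nor a Cannon--Thurston map onto it.
Thus the theorems of Floyd and Mj do not extend to finitely generated Kleinian groups of high dimension.

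The same lattice contains a finitely generated non-elementary subgroup whose Floyd boundary is a single point for every scaling function.
Every convergence action of this subgroup that is geometric in the sense of Gerasimov has a fixed point.

Both groups come from a flexible class of presentations that we call \emph{padded}.
A group with a padded presentation is virtually a convex cocompact Kleinian group.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Floyd maps and limit sets}
By a \emph{Kleinian group} we mean a discrete group $G$ of isometries of the real hyperbolic space $\Hn$, in any dimension.
A classical problem is to recover its limit set $\Lim G\subset\mathbb S^{n-1}$ from the word metric of $G$.
Floyd \cite{Fl80} did this for geometrically finite groups: he rescaled the Cayley graph, completed it, and mapped the resulting boundary onto $\Lim G$.
Gerasimov \cite{Ge12} constructed such \emph{Floyd maps} for all relatively hyperbolic groups.

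The geometrically infinite case starts with the sphere-filling curves of Cannon and Thurston \cite{CT07}.
For $n=3$ the problem was posed by Thurston \cite{Th82} and McMullen \cite{Mc01} and solved by Mj \cite{Mj14,Mj17}:
Cannon--Thurston maps exist for all finitely generated Kleinian groups, and their connected limit sets are locally connected.
Mj \cite{Mj18} asked what happens for $n>3$, in particular for closed surface groups.

For subgroups of abstract hyperbolic groups a Cannon--Thurston map need not exist.
The first example, a free subgroup, is due to Baker and Riley \cite{BR13}; see \cite{MO14,HMS25} for further ones.
The absence of the map does not by itself say anything about the topology of the limit set.

\subsection{Surface group theorem}
Let $\Gamma_n<\mathrm{Isom}\,\Hn$ be the group of $\mathbb Z[\sqrt2]$-integral isometries for the quadratic form
$$\sum_{i=0}^n t_i^2-\sqrt2\sum_{i<j}t_it_j,\qquad n\geqslant3.$$
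It is a cocompact arithmetic lattice, see \ref{lattice}. Our main result is the following.

\stmt{Surface group theorem {\rm(\ref{surfaceThm})}.}{For all sufficiently large $n$ the lattice $\Gamma_n$ contains a purely loxodromic subgroup,
isomorphic to the fundamental group of a closed orientable surface, whose limit set is connected and is not locally connected.}

Every Floyd boundary of a hyperbolic group is a quotient of its Gromov boundary, and a Hausdorff continuous image of the circle is locally connected.
So Mj's question has a negative answer in a strong form.

\stmt{Corollary.}{There is a Kleinian surface group whose limit set is not the image of its Gromov boundary, or of any of its Floyd boundaries,
under a continuous map, equivariant or not.}

As far as we know, no finitely generated group with connected and non-locally connected limit set was known before,
either among Kleinian groups or among subgroups of hyperbolic groups.

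\subsection{Geometric actions}
In \cite[9.2]{Ge12} a convergence action of a finitely generated group is called \emph{geometric} if the geodesics of the Cayley graph that stay far from the origin
look small in the action (see \ref{floyd}).
Gerasimov asked whether non-geometric actions exist.
The example of Baker and Riley provides one, compare \cite{GP13}.
But the acting group there is free, and it has many geometric actions as well.
The question remained whether a convergence group must have \emph{some} non-elementary geometric action, or a non-trivial Floyd boundary.
The latter is Question 8.11 of Tomar \cite{To21}; see also the introduction of \cite{Le18}.

\stmt{Collapse theorem {\rm(\ref{collapseThm})}.}{For all sufficiently large $n$ the lattice $\Gamma_n$ contains a finitely generated non-elementary subgroup $N$
whose Floyd boundary is a single point for every scaling function.
Every convergence action of $N$ that is geometric with respect to some finite generating set has a fixed point.}

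Ding and Zalloum \cite{DZ26} have recently shown that every convergence action on a perfect metrizable compactum is the boundary action of a proper action on a hyperbolic space.
Our theorems show that the word metric need not control this boundary, even when the space is $\Hn$.

\subsection{Padded presentations}
Both examples are obtained by writing down relations.

\deff{A finite presentation with relations $v_i=w_i$ is \emph{padded} if each $v_i$ is a nonempty word (the \emph{head}),
each $w_i$ is a positive word of length $17|v_i|+26$ (the \emph{pad}),
and no word of length two occurs at two different places in the collection of pads.}

The heads are arbitrary.

\stmt{Realization theorem {\rm(\ref{realization})}.}{A group with a padded presentation is torsion-free and hyperbolic.
It has a subgroup of finite index that embeds in $\Gamma_n$, for all large $n$, as a convex cocompact group.}

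The ingredients of this theorem have clear precedents.
Padding is the idea of Rips \cite{Ri82}.
Words without repeated two-letter subwords, and cutting relators into right-angled polygons, come from Wise \cite{Wi98}.
Comparing polygonal complexes with Coxeter groups by means of separability goes back to Haglund \cite{Ha06} and Haglund--Wise \cite{HW08}.
The closest earlier result is that of M.~Kapovich \cite{Kp05}, who realized acute even-sided polygons of finite groups as Kleinian groups.
We also use Agol's theorem \cite{Ag13}.

\subsection{The comb}
To prove the surface group theorem we project the limit set to a convex subcomplex of a $\CAT$ complex.
The image lies in the closure of a graph that resembles a comb, with infinitely many teeth whose sizes do not tend to zero.

Long teeth are produced as in \cite{BR13}: the stable letters that distort one free group are themselves distorted by a further letter.
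This is not enough, because teeth that extend to infinity can meet there.
The new device is a \emph{counter} built into the relations.
It lets a tooth grow long enough and then stops it.
Each tooth is therefore a finite tree that is attached to the rest of the comb at one point.

\subsection{The structure of the paper}
Section \ref{prelim} lists the results that we quote.
Sections \ref{octagons} and \ref{padded} prove the realization theorem and a convexity criterion.
The collapse theorem is proved in Section \ref{collapse} and the surface group theorem in Section \ref{surface}; these two sections are independent of each other.
Our argument gives no explicit bound on the dimension. This and other open points are discussed in Section \ref{remarks}.

\section{Preliminaries}\label{prelim}

\subsection{Notation and conventions}\label{conventions}
Sans serif capitals denote finite alphabets. A word is \emph{positive} if it contains no inverse letters.
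The set of positive words in $\s P$, including the empty word, is $\s P^*$.
The \emph{Cayley complex} of a presentation is the universal cover of the presentation complex.
Its vertices are the group elements, the edge labelled $a$ that starts at $g$ ends at $ga$, and the group acts from the left.

For a subgroup $H$ of a hyperbolic or Kleinian group, $\Lim H$ is the set of accumulation points of an orbit at infinity.
It does not change when $H$ is replaced by a subgroup of finite index.
If $H$ is finitely generated and one-ended then $\Lim H$ is connected, being a decreasing intersection of continua.

A finitely generated Kleinian group $G$ is \emph{convex cocompact} if an orbit map $G\to\Hn$ is a quasi-isometric embedding.
The orbit map then extends to a homeomorphism from the Gromov boundary of $G$ onto $\Lim G$,
and this homeomorphism identifies the two limit sets of each subgroup.

We use the following fact from general topology: a Hausdorff continuous image of a locally connected compactum is locally connected.

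\subsection{Floyd completions and geometric actions}\label{floyd}
Let $N$ be an infinite group with a finite generating set.
A \emph{scaling function} is a summable non-increasing sequence $f_k>0$ with $\inf f_{k+1}/f_k>0$.
Give the length $f_k$ to each edge of the Cayley graph at distance $k$ from $1$.
The completion of $N$ for the resulting metric is its \emph{Floyd completion}; the added points form the \emph{Floyd boundary}.

An action on a compactum with at least three points is a \emph{convergence action} if it is properly discontinuous on distinct triples.
The action on a Floyd completion is of this kind (\cite{Ka03}, \cite[4.2]{Ge12}), and its limit set is the Floyd boundary.
For a convergence action on a metrizable compactum, the group is virtually cyclic if there are exactly two limit points,
and has no fixed point if there are more than two \cite[Section 2]{Tu94}.

A convergence action of $N$ on $T$ extends to a convergence action on a compactum $N\sqcup T$, the \emph{attractor sum}, in which $N$ is open and discrete \cite[8.3]{Ge12}.
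The action is \emph{geometric} if for every neighborhood $\mathbf u$ of the diagonal in $(N\sqcup T)^2$ there is a finite set $E$ of edges of the Cayley graph such that
$(g,h)\in\mathbf u$ whenever no geodesic from $g$ to $h$ contains an edge of $E$.

\subsection{Projections}\label{projections}
Let $Y$ be a proper $\CAT$ space. We write $\overline Z$ for the closure of $Z\subset Y$ in $Y\cup\partial Y$.
Let $Z$ be closed, convex and nonempty. The nearest point projection $Y\to Z$ extends to a continuous retraction $\overline Y\to\overline Z$ \cite[Chapter 2]{BPP19}.
A point $q\in Z$ is the projection of $p\ne q$ if and only if $[q,p]$ makes an angle at least $\pi/2$ with every segment of $Z$ issuing from $q$ \cite[II.2]{BH99}.

\subsection{Separability}\label{separability}
Let $G$ be a hyperbolic group that is the fundamental group of a compact nonpositively curved cube complex.
By the theorems of Agol \cite{Ag13} and Haglund--Wise \cite{HW08}, every quasiconvex subgroup $H<G$ is \emph{separable}:
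for each $g\notin H$ there is a normal subgroup $G'$ of finite index with $g\notin HG'$.

\subsection{A Coxeter group and a lattice}\label{lattice}
For $n\geqslant3$ put
$$W_n=\gen{\,s_0,\dots,s_n\mid s_i^2=1,\ (s_is_j)^4=1\ (i\ne j)\,},$$
and let $\ell$ be its word length. A \emph{braid move} replaces a subword $stst$ by $tsts$, where $s,t$ are distinct generators.
By a theorem of Tits \cite[3.4]{Da08}, a word that is not of minimal length can be transformed by braid moves into a word containing a subword $ss$.

Define a symmetric bilinear form on $\mathbb R^{n+1}$ by $\beta(e_i,e_i)=1$ and $\beta(e_i,e_j)=-1/\sqrt2$ for $i\ne j$.
Its eigenvalues are $1+1/\sqrt2$, with multiplicity $n$, and $1-n/\sqrt2$.
So $\beta$ has signature $(n,1)$, while its Galois conjugate is positive definite.
Hence the matrices over $\mathbb Z[\sqrt2]$ that preserve $\beta$ and a sheet $\Hn$ of the hyperboloid form a cocompact lattice $\Gamma_n$ \cite[Chapter 6]{Mo15}.
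The geometric representation $s_i(v)=v-2\beta(v,e_i)e_i$ is faithful \cite[Chapter 5]{Hu90} and embeds $W_n$ in $\Gamma_n$.

\begin{prop}\label{coxeterCC}
The subgroup $W_n<\Gamma_n$ is convex cocompact.
\end{prop}
\begin{proof}
We may assume that $\Hn$ contains a positive multiple $o$ of $\sum e_i$. Then $\beta(o,\alpha)<0$ for every positive root $\alpha$.
For $w\in W_n$ exactly $\ell(w)$ positive roots are made negative by $w^{-1}$ \cite[5.6]{Hu90}.
Their mirrors are distinct and separate $o$ from $wo$.
Since $\Gamma_n$ is discrete and cocompact, a unit ball meets at most $K$ mirrors of its reflections, for some constant $K$.
So $\ell(w)\leqslant K(d(o,wo)+1)$.
\end{proof}

\section{Octagon complexes}\label{octagons}

\subsection{Convexity}
\deff{An \emph{octagon complex} is a connected locally finite combinatorial $2$-complex whose $2$-cells are octagons and whose vertex links contain no circuit of length less than $4$.}

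We make each $2$-cell a regular right-angled hyperbolic octagon and give all edges the same length.
The edges of the vertex links then have length $\pi/2$.
So a simply connected octagon complex is a proper $\CAT$ space \cite[II.5]{BH99}.
A subgraph is \emph{full} if it contains every edge whose two ends it contains.

\begin{prop}\label{localIso}
Let $f:Z\to Y$ be a combinatorial map of octagon complexes, with $Y$ simply connected.
If $f$ embeds each vertex link as a full subgraph, then $f$ is an isometric embedding. In particular its image is convex.
\end{prop}
\begin{proof}
A shortest path of length less than $\pi$ in a vertex link contains at most two vertices.
If its ends lie in a full subgraph then so does the whole path.
At an interior point of an edge, the space of directions consists of two poles joined by arcs of length $\pi$,
and the same conclusion holds for every subgraph containing the poles.
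Thus $f$ is a local isometry, and \cite[II.4.14]{BH99} applies.
\end{proof}

In particular the edges and the octagons of $Y$ are embedded and convex.

\begin{prop}\label{gate}
Let $Z,Z'$ be intersecting convex subcomplexes of a simply connected octagon complex.
The projection onto $Z'$ maps $Z$ into $Z\cap Z'$.
\end{prop}
\begin{proof}
Let $p\in Z\setminus Z'$ and let $q$ be the point of $Z\cap Z'$ nearest to $p$. It is not interior to an octagon.
The space of directions at $q$ is a graph with edges of length at least $\pi/2$, in which $Z,Z'$ determine subgraphs $\Delta,\Delta'$.
The direction $\xi$ of $[q,p]$ lies in $\Delta$, at distance at least $\pi/2$ from $\Delta\cap\Delta'$. In particular $\xi\notin\Delta'$.

Suppose that $d(\xi,\Delta')<\pi/2$. Then a closest point of $\Delta'$ is an end of an edge containing $\xi$ in its interior.
This edge lies in $\Delta$, so that point lies in $\Delta\cap\Delta'$, a contradiction.
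By \ref{projections}, $q$ is the projection of $p$ onto $Z'$.
\end{proof}

\subsection{Bands}
Let $Y$ be a simply connected octagon complex.
The sides of an octagon split into two sets of four pairwise disjoint sides.
Declare the sides in each of these sets equivalent.
A \emph{band} is a class of the equivalence relation so generated on the edges of $Y$.
The \emph{carrier} of a band is the union of its edges and of the octagons that contain them.

\begin{prop}\label{bands}
Let $E$ be a band.

$\s a:$ The carrier of $E$ is convex, and distinct edges of $E$ are disjoint.

$\s b:$ If $e_1e_2e_3$ is an edge path without backtracking and $e_1,e_3\in E$, then it runs along the boundary of an octagon.
\end{prop}
\begin{proof}
We build a complex $Z$ over $Y$. Start with a copy of an edge of $E$ and call it marked.
Glue to it a copy of each octagon that contains this edge, and mark the other three sides of the same set in each copy.
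To each newly marked side glue copies of all the other octagons of $Y$ that contain its image, and continue in this way.
The marked edges map onto $E$, and $Z$ maps onto the carrier.

Each vertex of $Z$ lies on exactly one marked edge. Its link maps isomorphically onto the star of that edge in the corresponding link of $Y$.
A star is full because the links have no triangles. By \ref{localIso}, $Z$ embeds as a convex subcomplex. This proves $\s a$.

In $\s b$ the edge $e_2$ has both ends in $Z$, so it lies in $Z$. It is not marked, by $\s a$.
Hence it is a side of an octagon of $Z$ whose two adjacent sides are marked. By $\s a$ these are $e_1$ and $e_3$.
\end{proof}

\subsection{Embedding in the Coxeter group}
\begin{prop}\label{octagonKleinian}
Let $G$ be the fundamental group of a finite octagon complex. Then $G$ is torsion-free and hyperbolic.
Some subgroup $G'$ of finite index embeds in $\Gamma_n$, for all large $n$, as a convex cocompact group.
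\end{prop}
\begin{proof}
The first assertion holds because $G$ acts freely and cocompactly on the $\CAT$ universal cover $Y$.
Join the center of each octagon to the midpoints of its sides.
This gives a nonpositively curved square complex, so \ref{separability} applies to $G$.

Call two edges of $Y$ \emph{near} if they lie on an edge path of length at most three. Call two bands near if they contain near edges.
Let $H$ be the stabilizer of a band $E$. An element of $G$ taking an edge of $E$ to an edge of $E$ belongs to $H$, so $E/H$ is finite.
Thus $H$ acts cocompactly on the convex carrier of $E$, and is therefore quasiconvex and separable.
Also, the bands near $E$ form finitely many $H$-orbits.
So the elements $g\notin H$ such that $gE$ is near $E$ form finitely many double cosets $Hg_iH$.
A normal subgroup $G'$ of finite index with $g_i\notin HG'$ for all $i$ misses these double cosets.
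Choose $G'$ that does this for a representative of each of the finitely many $G$-orbits of bands.
By normality, no two distinct bands in one $G'$-orbit are near.

Colour each edge by the $G'$-orbit of its band. There are finitely many colours.
For large $n$ we may regard them as distinct generators of $W_n$.
Near edges of the same colour lie in the same band, so \ref{bands} gives the following.
\begin{itemize}
\item[(i)] Distinct edges at a vertex have distinct colours.
\item[(ii)] The boundary of each octagon reads $(st)^4$ with $s\ne t$.
\item[(iii)] A path reading $stst$ with $s\ne t$ runs along the boundary of an octagon.
\end{itemize}
For (iii), apply \ref{bands}$\s b$ to the first three edges and to the last three.
The two octagons share a corner, so they coincide.

Fix a vertex $o$ of $Y$. By (ii), the element of $W_n$ read along a path from $o$ depends only on the endpoint.
The colouring is $G'$-invariant, so the paths from $o$ to $go$ define a homomorphism $\rho:G'\to W_n$.

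Consider a shortest edge path from $o$ to $go$.
By (ii) and (iii), a braid move on its label yields the label of another shortest path with the same ends.
By (i), no such label contains $ss$. By the theorem of Tits the label has minimal length.
So $\ell(\rho(g))$ is the distance from $o$ to $go$ in the $1$-skeleton of $Y$.
Hence $\rho$ is injective and is a quasi-isometric embedding. Now apply \ref{coxeterCC}.
\end{proof}

\section{Padded presentations}\label{padded}

\subsection{Pads}
\begin{prop}\label{pads}
$\s a:$ Over an alphabet of $m$ letters there are positive words of any prescribed lengths with sum at most $m(m-1)$,
in which no two-letter subword occurs twice and no letter is followed by itself.

$\s b:$ The pads of a padded presentation freely generate a subgroup of the free group on its generators.
\end{prop}
\begin{proof}
For $\s a$, list the vertices along an Euler circuit of the complete directed graph without loops, and take disjoint subwords of the list.
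For $\s b$, note that in a reduced product of pads and their inverses each factor loses at most one letter at each end.
\end{proof}

\subsection{Cutting the cells}\label{cutting}
Consider the $2$-cell of a relation $v=w$ in a padded presentation, and put $k=|v|$.
Its boundary consists of two paths with common ends, the head and the pad.
From each of the $k+1$ vertices of the head, including its ends, draw three \emph{diagonals}.
They go to distinct interior vertices of the pad and do not cross.
The resulting regions are of three kinds:
\begin{itemize}
\item two regions bounded by one diagonal and a part of the pad;
\item $2(k+1)$ regions bounded by two diagonals and a part of the pad;
\item $k$ regions bounded by two diagonals, an edge of the head and a part of the pad.
\end{itemize}
Give them $7$, $6$ and $5$ edges of the pad respectively. This is possible because
$$2\cdot7+2(k+1)\cdot6+5k=17k+26.$$
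All the regions are now octagons.

\begin{prop}[Realization theorem]\label{realization}
The complex of a padded presentation, subdivided in this way, is an octagon complex.
So its fundamental group is torsion-free and hyperbolic, and has a subgroup of finite index that embeds in $\Gamma_n$, for all large $n$, as a convex cocompact group.
\end{prop}
\begin{proof}
We examine the link of the unique vertex. The ends of the diagonals are vertices of degree two in it.
The corner of a cell at a vertex of the head has become a path of length $4$, so it lies on no shorter circuit.
The corner at a subword $ab$ of a pad has become a path of length $1$ or $2$ from the terminal end of $a$ to the initial end of $b$.
No subword $ab$ is repeated, so these paths form a subdivision of a bipartite graph without multiple edges.
Hence all circuits have length at least $4$. The rest is \ref{octagonKleinian}.
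\end{proof}

\subsection{Saturated subcomplexes}
Let $X$ be the Cayley complex of a padded presentation, with the metric given by the octagons.
From now on the words `cell' and `subcomplex' refer to the original cell structure, without diagonals.

\deff{Let $Z\subset Y$ be subcomplexes of $X$. We say that $Z$ is \emph{saturated} in $Y$ if it is connected and contains every cell of $Y$ whose pad has two consecutive edges in $Z$.}

\begin{prop}\label{saturated}
Let $Y\subset X$ be a simply connected subcomplex with its own path metric. Then every subcomplex $Z$ saturated in $Y$ is convex in $Y$.
\end{prop}
\begin{proof}
By \ref{localIso} it suffices to check that the links of $Z$ are full.
Take a corner of an octagon in a cell $R\subset Y$, and suppose that both its sides lie in $Z$.
If one of them is a diagonal then $R\subset Z$, because $Z$ consists of whole cells.
Otherwise the corner was not subdivided, so its sides are consecutive edges of the pad. Again $R\subset Z$.
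\end{proof}

\section{Collapse of the Floyd boundary}\label{collapse}

\subsection{Distortion of normal subgroups}
\begin{prop}\label{distortion}
Let $N$ be a finitely generated normal subgroup of a finitely generated group $G$, with word lengths $|\cdot|_N$ and $|\cdot|_G$.
Suppose that $|g|_N$ is not bounded on $N$ by an exponential function of $|g|_G$.
Then $N$ fixes a point in each of its geometric actions and in each of its Floyd boundaries.
\end{pr\
op}
\begin{proof}
Choose $\lambda\geqslant2$ such that conjugation by each generator of $G$, or by its inverse, is $\lambda$-Lipschitz on $N$.
By the hypothesis there are $g_k\in N$ with
$$|g_k|_N\geqslant k+2\ell_k,\qquad\text{where }\ell_k=\lambda^{|g_k|_G}.$$
Let $a$ be a generator of $N$. In the Cayley graph of $N$ the distance from $g_k$ to $ag_k$ is $|g_k^{-1}ag_k|_N\leqslant\ell_k$.
So every geodesic joining them has length at most $\ell_k$ and stays at distance at least $r_k=\lceil k+\ell_k\rceil$ from $1$.

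For a geometric action, the pairs $(g_k,ag_k)$ therefore approach the diagonal.
The same holds in a Floyd completion: the Floyd distance is at most $r_kf_{r_k}$, which tends to zero because $f$ is monotone and summable.
In both cases an accumulation point of $(g_k)$ lies outside $N$ and is fixed by every generator $a$.
\end{proof}

\subsection{The example}
\begin{prop}[Collapse theorem]\label{collapseThm}
For all large $n$ there is a finitely generated non-elementary subgroup $N<\Gamma_n$ such that every geometric action of $N$ has a fixed point
and every Floyd boundary of $N$ is a single point.
\end{prop}
\begin{proof}
Let $Q=\gen{\s T\mid\s R}$ be a finitely presented group with unsolvable word problem; it exists by the Novikov--Boone theorem.
Let $G$ have generators $\s T\sqcup\s A$ and one relation for each of the heads
$$tat^{-1},\qquad t^{-1}at,\qquad r\qquad\qquad(t\in\s T,\ a\in\s A,\ r\in\s R),$$
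with pads in $\s A^*$. The total length of the pads required grows linearly in $|\s A|$, so by \ref{pads} they exist when $\s A$ is large.
The subgroup $\gen{\s A}$ is normal, with quotient $Q$.

Let $G'<\Gamma_n$ be the subgroup of finite index given by \ref{realization}, and put $N=G'\cap\gen{\s A}$.
This group is finitely generated and normal in $G'$, and $G'/N$ has finite index in $Q$.
Suppose that $|g|_N$ were bounded by an exponential function of $|g|_{G'}$.
Then one could decide whether $g\in G'$ lies in $N$ by comparing it, in the hyperbolic group $G'$, with a finite list of words.
This would solve the word problem in $G'/N$ and hence in $Q$.
So \ref{distortion} applies, for every finite generating set of $N$.

Virtually cyclic subgroups of hyperbolic groups are undistorted, so $N$ is not virtually cyclic.
Being a subgroup of a convex cocompact group, it is therefore non-elementary.
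By \ref{floyd}, a Floyd boundary in which $N$ has a fixed point is a single point.
\end{proof}

\section{A surface group with a non-locally connected limit set}\label{surface}

\subsection{The presentation}\label{presentation}
The generators of our group $G$ are two letters $x,z$ and five alphabets $\s P,\s Q,\s A,\s B,\s Y$.
In the relations below $p\in\s P$, $q\in\s Q$, $b\in\s B$ and $d\in\s A\cup\s B$ are arbitrary.
The symbol $[\s P]$ stands for a pad in $\s P^*$, a new one in each relation, and similarly for the other alphabets.
\begin{align}
&xpx^{-1}=[\s P], && xqx^{-1}=[\s Q];\tag{R1}\\
&pdp^{-1}=[\s A], && pzdz^{-1}p^{-1}=[\s A], \qquad pz^2p^{-1}z^{-1}=[\s A];\tag{R2}\\
&qz^{-1}bzq^{-1}=[\s B], && qzq^{-1}z^{-1}=[\s B];\tag{R3}\\
&x^2\prod_{d\in\s A\cup\s B}d^2=\prod_{y\in\s Y}y^2.\tag{R4}
\end{align}
Take $|\s P|=|\s Q|=78$. Then \ref{pads} supplies the pads of (R1), which have length $77$.
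Next take $|\s A|=|\s B|$ so large that \ref{pads} supplies the pads of (R2) and (R3); their total length is linear in $|\s A|$.
None of these pads contains a square of a letter.
Finally let $\sigma$ be the left side of (R4) and take $2|\s Y|=17|\sigma|+26$.
The presentation is now padded.

We use the following subgroups:
$$H=\gen{\s A,\s B},\quad L=\gen{\s B},\quad C=\gen{\s P,\s Q},\quad U=\gen{H,z,C},\quad V=\gen{C,x},$$
$$G_1=\gen{U,V},\qquad F=\gen{H,x},\qquad S=\gen{F,\s Y}.$$

\begin{prop}\label{algebra}
The groups $H$, $C$ and $F$ are free on the indicated letters, and $H\cap C=1$.
The group $U$ is presented by {\rm(R2)} and {\rm(R3)}, the group $V$ is presented by {\rm(R1)}, and
$$G_1=U*_CV,\qquad G=G_1*_{\gen\sigma}\gen{\s Y}.$$
The group $S$ is the fundamental group of a closed hyperbolic surface.
\end{prop}
\begin{proof}
We build $G$ in stages. Let $D$ be the free group on $\s A\cup\s B\cup\{z\}$.
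For a fixed $p$, the relations (R2) send the free basis $\{d,\,zdz^{-1},\,z^2\}$ of a subgroup of index two in $D$
to a set consisting of distinct pads and of one element $wz$, where $w$ is a pad.
By \ref{pads}$\s b$ this set is again a free basis of a subgroup.
The same holds for a fixed $q$ and the free basis $\{z^{-1}bz,\,z\}$ of $\gen{\s B,z}$.
So (R2) and (R3) define a multiple HNN extension $U$ of $D$ with stable letters $\s P\cup\s Q$.
Killing $D$ retracts $U$ onto the free group $C$; hence $D\cap C=1$.

By \ref{pads}$\s b$, (R1) defines an HNN extension $V$ of $C$. Thus (R1)--(R3) present $U*_CV$.
Both $H<U$ and $\gen x<V$ meet $C$ trivially, so $F=H*\gen x$.
In particular $\sigma$ has infinite order, and (R4) gives the second amalgam.
By the normal form theorem $S=F*_{\gen\sigma}\gen{\s Y}$.
So $S$ has the single defining relation (R4), which is that of a closed non-orientable surface.
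\end{proof}

Let $X$ be the Cayley complex of $G$. By \ref{algebra} it contains the Cayley complexes
$X_1$, $X_U$, $X_V$ of $G_1$, $U$, $V$, and the Cayley trees $X_C$, $X_H$, $X_F$.
Looking at the alphabets of the pads, we see that $X_1$ and $X_V$ are saturated in $X$. So they are convex.
Let
$$\pi_1:\overline X\to\overline{X_1},\qquad\pi_V:\overline{X_1}\to\overline{X_V}$$
be the projections, and put $\pi=\pi_V\circ\pi_1$. This map is continuous and $V$-equivariant.
Our goal is to show that $\pi(\Lim S)$ is not locally connected.

\subsection{The teeth are long}
The exponent of $z$ is the counter. Each letter of $\s P$ doubles the available supply, and each letter of $\s Q$ uses up one unit.

\begin{prop}\label{lower}
Let $u\in\s P^*$, $v\in\s Q^*$ and $|v|<2^{|u|}$. Then $x^juv\in\pi(\Lim S)$ for every $j\in\mathbb Z$.
\end{prop}
\begin{proof}
For $m\geqslant0$ put
$$H_m=\gen{z^kHz^{-k}:0\leqslant k\leqslant m},\qquad L_m=\gen{z^kLz^{-k}:0\leqslant k\leqslant m}.$$
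If $w\in H$ then $(wz)^k\in H_kz^k$, and likewise for $L$.

Let $h\in H$ and $\varepsilon\in\{0,1\}$. By (R2),
$$p\,z^{2k+\varepsilon}hz^{-2k-\varepsilon}\,p^{-1}=(wz)^kh'(wz)^{-k}\qquad\text{with }w,h'\in H.$$
Hence $pH_mp^{-1}\subset H_{\lfloor m/2\rfloor}$. Now let $h\in L$. By (R3),
$$q\,z^khz^{-k}\,q^{-1}=(wz)^{k+1}h'(wz)^{-k-1}\qquad\text{with }w,h'\in L.$$
Hence $qL_mq^{-1}\subset L_{m+1}$. Since $|v|<2^{|u|}$, we obtain
$$uvL(uv)^{-1}\subset uH_{|v|}u^{-1}\subset H.$$

Fix $b\in\s B$ and put $g=x^juv$. The ray $g,gb,gb^2,\dots$ is saturated, because no pad contains $bb$. So it is geodesic.
It meets $X_V$ only at $g$, so by \ref{gate} and continuity $\pi$ maps its endpoint to $g$.
The elements $gb^k(uv)^{-1}$ lie in $x^jH\subset S$ and stay at bounded distance from the ray. Hence the endpoint belongs to $\Lim S$.
\end{proof}

\subsection{The teeth are finite}
Let $T\subset X_C$ be the subtree with vertex set
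$$\{uv:\ u\in\s P^*,\ v\in\s Q^*,\ |v|\leqslant2^{|u|}+1\}.$$

\begin{prop}\label{hull}
There is a subcomplex $Z$, saturated in $X_U$, such that $X_H\subset Z$ and $Z\cap X_C\subset T$.
\end{prop}
\begin{proof}
Let $M_1\subset U$ be the monoid generated by $H$ and the elements $p$, $pz$ for $p\in\s P$.
Let $M'$ be the monoid generated by $L$ and the elements $qz^{-1}$ for $q\in\s Q$. Put $M_2=M_1M'$.
Thus $M_1\subset M_2$, $M_1H=M_1$ and $M_2L=M_2$.
Say that a cell is \emph{based} at the vertex where its head and its pad start. Let $Z$ be the union of
\begin{itemize}
\item the $\s A$-edges with ends in $M_1$ and the (R2)-cells based in $M_1$;
\item the $\s B$-edges with ends in $M_2$ and the (R3)-cells based in $M_2$.
\end{itemize}
It contains $X_H$. It is connected, because each step $g\mapsto gp,\ gpz,\ gqz^{-1}$ used to generate $M_1$ and $M_2$ runs along the head of a cell of $Z$.

Consider a cell of $Z$ based at $g$.
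For an (R2)-cell, the $\s A$-edges and $\s B$-edges on its boundary have their ends in $gH\cup gpH\cup gpzH\subset M_1$.
An (R3)-cell has no $\s A$-edges, and its $\s B$-edges have their ends in $gL\cup gqz^{-1}L\subset M_2$.
So every $\s A$-edge of $Z$ has its ends in $M_1$, and every $\s B$-edge of $Z$ has its ends in $M_2$.
It follows that an (R2)-cell with a pad edge in $Z$ is based in $M_1H=M_1$, and an (R3)-cell with a pad edge in $Z$ is based in $M_2L=M_2$.
Hence $Z$ is saturated in $X_U$.

The tree $X_C$ is also saturated in $X_U$. By \ref{saturated}, $Z\cap X_C$ is a subtree containing $1$.
So it suffices to show that its edges lie in $T$.

Kill $H$ in $U$. The quotient
$$\overline U=\gen{z,\s P,\s Q\mid zp=pz^2,\ zq=qz}$$
is a multiple HNN extension of the infinite cyclic group $\gen z$, and it retracts onto $C$ by killing $z$.
So an equality $cz^i=c'z^{i'}$ in $\overline U$, with $c,c'\in C$, implies $c=c'$ and $i=i'$.
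Since $uz^i\cdot pz^\varepsilon=up\,z^{2i+\varepsilon}$, induction shows that the images of the elements of $M_1$ and of $M_2$ have respectively the forms
\begin{equation}\label{counter}
uz^i\quad\text{and}\quad uv\,z^{i-|v|},\qquad u\in\s P^*,\ v\in\s Q^*,\ 0\leqslant i<2^{|u|}.
\end{equation}

In a cell of $X_U$ based at $g$, with pad $w$, the two edges labelled by a stable letter start at $g$ and at one of $gw$, $gwz$.
So each $\s P$-edge of $Z$ starts in $M_1\cup M_1z$, and each $\s Q$-edge of $Z$ starts in $M_2\cup M_2z$.
Suppose that such an edge starts at $c\in C$.
For a $\s P$-edge, (\ref{counter}) gives $c\in\s P^*$.
For a $\s Q$-edge it gives $c=uv$ with $|v|\in\{i,i+1\}$, so $|v|\leqslant2^{|u|}$.
In both cases the edge lies in $T$.
\end{proof}

\subsection{The projection of the limit set}
Let $I$ be the line formed by the $x$-edges through $1$. The \emph{comb} is the subgraph
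$$K=I\cup\bigcup_{j\in\mathbb Z}x^jT\ \subset\ X_V.$$
The homomorphism $V\to\mathbb Z$ that counts the exponent of $x$ shows that the trees $x^jT$ are disjoint and that $x^jT\cap I=\{x^j\}$.

\begin{prop}\label{upper}
$\pi(\Lim S)\subset\overline K$.
\end{prop}
\begin{proof}
By continuity it suffices to show that $\pi(S)\subset K$. We prove that $\pi_1(S)\subset X_F$ and $\pi_V(X_F)\subset K$.

\emph{Step 1.} The presentation complex of $G$ is obtained from that of $G_1$ by attaching a compact surface along the loop $\sigma$.
So $X$ is a tree of spaces for the splitting $G_1*_{\gen\sigma}\gen{\s Y}$.
Let $s\in S\setminus F$, and write its normal form in $F*_{\gen\sigma}\gen{\s Y}$ as $fy\cdots$, with $f\in F$ and $y\in\gen{\s Y}\setminus\gen\sigma$.
This is also a normal form in $G$. Hence every path from $s$ to $X_1$ first meets $X_1$ on the line through $f$ that reads $\cdots\sigma\sigma\cdots$.
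This line lies in $X_F$, so $\pi_1(s)\in X_F$. For $s\in F$ we have $\pi_1(s)=s$.

\emph{Step 2.} The complex $X_1$ consists of translates of $X_U$ and $X_V$, glued along translates of $X_C$ according to the Bass--Serre tree of $U*_CV$.
For a coset $gC\subset U$, let the \emph{branch} at $gC$ be the union of the translates that are separated from $X_U$ by the edge $gC$ of that tree.
It contains $gX_V$ and meets $X_U$ in $gX_C$. Distinct branches are disjoint.

Let $Y$ be the union of $X_U$ and of all branches except the one at $C$.
It is simply connected, and we give it its own path metric. The tree $X_C$ is saturated in $Y$, since the cells with pads in $X_C$ lie in $X_V$.
A path in $X_1$ from a point $\eta\in Y$ to $X_V$ stays in $Y$ until it meets $X_C\subset X_V$.
So $\pi_V(\eta)$ is the projection of $\eta$ onto $X_C$ in the space $Y$.

\emph{Step 3.} Take $Z$ from \ref{hull}. Let $Z'$ be the union of $Z$ and of all branches of $Y$ that meet $Z$.
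We claim that the connected complex $Z'$ is saturated in $Y$.
A cell that lies in a branch and has an edge in $Z'$ lies in one of the added branches.
The pad of a cell of $X_U$ consists of $\s A$-edges or $\s B$-edges, and such an edge of $X_U$ belongs to $Z'$ only if it belongs to $Z$.
Since $Z$ is saturated in $X_U$, the claim follows.
By \ref{saturated}, \ref{gate} and Step 2,
$$\pi_V(Z')\subset Z'\cap X_C=Z\cap X_C\subset T.$$

\emph{Step 4.} Let $\Phi\subset X_F$ be the subtree spanned by the reduced words that do not begin with $x^{\pm1}$.
Such a word either lies in $H$ or begins with $hx^{\pm1}$, where $h\in H\setminus\{1\}$.
Since $H$ and $\gen x$ meet $C$ trivially, its decomposition into syllables is a normal form in $U*_CV$.
So, in the second case, the part of its path after $h$ lies in the branch at $hC$.
We have $hC\ne C$ and $h\in Z$, so this branch is contained in $Z'$. Thus $\Phi\subset Z'$.

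Finally $X_F=I\cup\bigcup_jx^j\Phi$, and $\pi_V$ commutes with $x$. Hence $\pi_V(X_F)\subset K$.
\end{proof}

\subsection{Proof of the surface group theorem}
\begin{prop}[Surface group theorem]\label{surfaceThm}
For all large $n$ the lattice $\Gamma_n$ contains a purely loxodromic closed orientable surface group whose limit set is connected and is not locally connected.
\end{prop}
\begin{proof}
Fix $p\in\s P$ and $q\in\s Q$. By (R1), the elements $u_k=x^kpx^{-k}$ and $v_k=x^kqx^{-k}$ are words of length $77^k$ in $\s P^*$ and $\s Q^*$ respectively.
Let the \emph{tooth} $T_k\subset x^{-k}T$ be the subtree with vertices
$$x^{-k}u_kv,\qquad v\in\s Q^*,\quad|v|\leqslant2^{|u_k|}+1.$$
It is finite, and the rest of the comb is attached to it only at its root
$$r_k=x^{-k}u_k=p\,x^{-k}.$$
Therefore $T_k\setminus\{r_k\}$ is open and closed in $\overline K\setminus\{r_k\}$.
Since $0<|v_k|<2^{|u_k|}$, this set contains the vertex
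$$t_k=x^{-k}u_kv_k=pq\,x^{-k},$$
and $t_k\in\pi(\Lim S)$ by \ref{lower}.

The rays $(px^{-k})_{k\geqslant0}$ and $(pqx^{-k})_{k\geqslant0}$ are disjoint. Together with the $q$-edge from $p$ to $pq$ they form a line.
No pad contains $x$, so this line is saturated and hence geodesic.
Thus $r_k\to\mathfrak r$ and $t_k\to\mathfrak t$ for two \emph{distinct} points $\mathfrak r,\mathfrak t\in\partial X_V$.
The set $\pi(\Lim S)$ is compact, so it contains $\mathfrak t$.

Let $J$ be a connected neighborhood of $\mathfrak t$ in $\pi(\Lim S)$. By \ref{upper}, $J\subset\overline K$.
For large $k$ it contains the point $t_k\in T_k\setminus\{r_k\}$ as well as the point $\mathfrak t\notin T_k$. So it contains $r_k$.
Hence the closure of every such $J$ contains $\mathfrak r$, and $\pi(\Lim S)$ is not locally connected at $\mathfrak t$.
By \ref{conventions}, $\Lim S$ is not locally connected. It is connected because $S$ is one-ended.

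Let $G'<\Gamma_n$ be the convex cocompact subgroup of finite index in $G$ given by \ref{realization}.
Let $S'$ be an orientable surface group of finite index in $S\cap G'$.
It is purely loxodromic, since $G'$ is torsion-free and convex cocompact.
By \ref{conventions}, its limit set in $\mathbb S^{n-1}$ is homeomorphic to $\Lim S$.
\end{proof}

\section{Remarks}\label{remarks}

\subsection{Rips construction for Kleinian groups}
The first part of the proof of \ref{collapseThm} works for every finitely presented group $Q$.
So some subgroup of finite index in $Q$ is the quotient of a convex cocompact Kleinian group by a finitely generated normal subgroup.
The dimension that we obtain depends on $Q$.

\subsection{The dimension}
By Mj's theorems, neither of our examples exists in $\mathbb H^3$.
Our dimension is governed by the number of colours in \ref{octagonKleinian}. This comes from separability, and we have not estimated it.

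{\sc Question 1.} Is every connected limit set of a finitely generated Kleinian group in $\mathbb H^4$ locally connected?

\subsection{Geometric actions}
For a hyperbolic group, the limit set of a geometric action is a quotient of the Gromov boundary \cite[4.1]{Ge12}.
So the Kleinian action of the surface group of \ref{surfaceThm} is not geometric for any finite generating set.
The group $N$ of \ref{collapseThm} has no non-elementary geometric action at all.

We do not settle Gerasimov's other question, whether geometricity can depend on the generating set.
Nor do we settle the question of Levcovitz \cite{Le18}, whether a thick group can have a non-trivial convergence action.
He proved that thick groups have trivial Floyd boundary. The collapse theorem shows that this property alone does not rule out such an action.

{\sc Question 2.} Is there a finitely generated Kleinian group whose limit set is connected but not path connected?

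\end{document}
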